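\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Strong convergence for extensions with free kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
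\keywords{Strong convergence, reduced group $C^*$-algebra, automorphisms of free groups, exact group, surface braid group, random lift}

\begin{abstract}
Let $F$ be a non-abelian free group of finite rank. A countable group is called purely finite field if the norm of its reduced $C^*$-algebra is the pointwise limit of the norms given by a sequence of unitary representations with finite image.

We prove that for $F$ such representations can be chosen to extend to the whole group $\Aut(F)$. We deduce that every extension with kernel $F$ of an exact, purely finite field group is again purely finite field, whatever the action on $F$.

This applies to all semidirect products of finitely generated free groups, including non-linear ones, to braid groups of aspherical surfaces, and to mapping class groups of punctured tori.

The representations are built from Cayley graphs whose edges carry signs given by random polynomials on a homology cover.
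\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Strongly convergent representations of free groups were first constructed by Haagerup and Thorbj{\o}rnsen \cite{HT}. They have since become a tool in operator algebras and in spectral geometry, and it is a basic problem to decide which groups have them. See \cite{Mag} for a survey.

Let $\Gamma$ be a countable group and $\lambda_\Gamma$ its regular representation. A sequence $\pi_i$ of finite-dimensional unitary representations of $\Gamma$ \emph{converges strongly} if
$$\lim_{i\to\infty}\|\pi_i(a)\|=\|\lambda_\Gamma(a)\|\quad\text{for all }a\in\C[\Gamma].$$
If such a sequence exists, $\Gamma$ is called \emph{purely matricial field} (PMF) \cite{MdlS}. If the $\pi_i$ can be chosen with finite image, $\Gamma$ is called \emph{purely finite field} (PFF) \cite{GKMP}.

Free groups are PFF by \cite{BC}, and limit groups by \cite{LM}. Right-angled Artin groups are PMF by \cite{MT}. It is shown in \cite{GKMP} that virtually special groups are PFF, and that both properties pass to doubles over separable subgroups and to graph products of exact residually finite groups. Extensions by exact groups are studied in \cite{GKM}. On the other hand, $\SL_4(\Z)$ is not PMF \cite{MdlS}.

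To our knowledge, it has remained open whether every semidirect product of two finitely generated free groups is PMF. The difficulty is that a representation of a group $\Gamma$ restricts on a normal subgroup $F$ to a $\Gamma$-invariant representation, and the usual random representations of a free group are very far from invariant. For example, in rank at least $3$ the $\Aut(F)$-orbit of a Haar random representation is dense \cite{Gel}, so it accumulates at the trivial representation. Our main result removes this difficulty for all automorphisms at once.

\begin{introthm}[\S\ref{sec:A}]\label{thm:A}
Let $F$ be a free group of finite rank $n\geq2$, identified with its group of inner automorphisms. Then $\Aut(F)$ has a sequence of unitary representations with finite image whose restrictions to $F$ converge strongly.
\end{introthm}

These restrictions $\sigma_i$ satisfy $\sigma_i\circ\alpha\simeq\sigma_i$ for every $\alpha\in\Aut(F)$. Thus the convergence is uniform over all free bases of $F$.

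Recall that a countable group is \emph{exact} if its reduced $C^*$-algebra is exact, see \cite[\S5.1]{BO}.

\begin{introthm}[\S\ref{subsec:B}]\label{thm:B}
Let $1\to F\to\Gamma\to\Lambda\to1$ be an extension, where $F$ is free of finite rank at least $2$ and $\Lambda$ is countable and exact. If $\Lambda$ is PFF (resp.\ PMF) then so is $\Gamma$.
\end{introthm}

The extension need not split, and nothing is assumed about the action on $F$.

\subsection{Additional results}
Theorem \ref{thm:B} can be iterated, since exactness passes to extensions \cite{KW}.

\begin{introcor}[\S\ref{subsec:C}]\label{cor:C}
The following groups are PFF.
\begin{enumerate}[(i)]
\item Every iterated semidirect product $F^{(m)}\rtimes(\cdots\rtimes(F^{(2)}\rtimes F^{(1)}))$ of finitely generated free groups.
\item The braid groups of every compact connected surface other than the sphere and the projective plane.
\item The mapping class groups of the sphere and of the torus with finitely many punctures.
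\item The Artin groups of types $B$ and $D$, and $\Aut(F_2)$.
\end{enumerate}
\end{introcor}

Part (i) includes the fundamental groups of complements of fiber-type hyperplane arrangements \cite{FR}. It also includes the group $F_3\rtimes F_2$ in which the two generators of $F_2$ fix $x_1,x_2$ and send $x_3$ to $x_3x_1$ and $x_3x_2$ respectively. This group is not linear \cite{FP}, and hence not virtually special.

\subsection{Open questions}
Our method leaves the following questions unanswered.
\begin{enumerate}
\item Does Theorem \ref{thm:A} hold for closed surface groups in place of $F$?
\item Is $\Out(F_n)$ PMF for $n\geq3$? Are the mapping class groups of genus at least $3$ PMF?
\item How small can the representations in Theorem \ref{thm:A} be? Ours are enormous.
\end{enumerate}

\subsection{Structure of the paper}
In \S\ref{sec:prel} we collect facts on strong convergence, signed Cayley graphs and characteristic quotients of $F$.

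In \S\ref{sec:count} we bound the weight of closed walks in the mod $2$ homology cover of a graph of large girth. This is a weighted form of the path counting of Mohanty, O'Donnell and Paredes \cite{MOP}. The use of random signs, and of limited independence for them, goes back to Bilu and Linial \cite{BL}.

In \S\ref{sec:A} we prove Theorem \ref{thm:A}. Let us describe the argument. We take a characteristic finite quotient $G$ of $F$ that covers the homology cover of a graph $Y$ of large girth. A point of $G$ then has one $\FF_2$-coordinate for each edge of $Y$. We put signs on the Cayley graph of $G$, given by a random polynomial of degree $k$ in these coordinates. The trace method shows that the resulting representation is unlikely to have an eigenvalue above the free bound, but the probability is much too large for a union bound over $\Aut(F)$.

Two observations close the gap. First, automorphisms act on the top $j$ degrees of the polynomial through a comparatively small finite group. Second, one excessive eigenvalue forces many. Suppose that it lives on a subcube with $r$ free coordinates, where $r$ is essentially minimal. We show that coordinates can be frozen one after another so that both halves keep an excessive eigenvalue. This gives nearly $r^k$ subcubes, on which we obtain a product bound for the probability. The terms of degree at most $k-j$, which we do not control, have only about $r^{k-j}$ coefficients on the original subcube, so a union bound over them is affordable.

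One polynomial only handles a limited range of $r$. We therefore add up polynomials of slowly decreasing degrees, in growing $\Aut(F)$-invariant spaces of linear forms.

In \S\ref{sec:B} we deduce Theorem \ref{thm:B} and Corollary \ref{cor:C}. The passage from the kernel to the extension is a standard use of exactness, and we claim no novelty for it; compare \cite{GKMP,GKM}.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
Until the end of \S\ref{sec:A}, $F$ is free on $x_1,\dots,x_n$ with $n\geq2$, and $\lambda:=\lambda_F$. We write $B_\ell$ for the set of words of length at most $\ell$. For $a\in\C[F]$ we let $|a|\in\C[F]$ be the element with coefficients $|a(w)|$. Powers are taken in $\C[F]$, and for $X\subset F$ we put $a(X):=\sum_{w\in X}a(w)$. The symbol $\log$ denotes the natural logarithm.

Let $N\subset F$ be a normal subgroup. Its \emph{girth} is the least length of a non-trivial element. The Cayley graph of $F/N$ has an edge $(q,l)$ from $q$ to $qx_l$ for each $q\in F/N$ and $1\leq l\leq n$. Let $N^2$ be the subgroup generated by the squares in $N$. Then $N/N^2$ is the mod $2$ homology of this graph. Hence $w\in N^2$ if and only if the path spelled by $w$, from any vertex, traverses every edge an even number of times.

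\subsection{Strong convergence}

\begin{lemma}[{see \cite{Mag}, \cite[Lemma 7.1]{LM}, \cite[\S2]{GKMP}}]\label{lem:std}
$\,$
\begin{enumerate}[(i)]
\item\label{it:ampl} If $\pi_i$ converge strongly then $\|\pi_i(a)\|\to\|\lambda_\Gamma(a)\|$ also for every matrix $a$ over $\C[\Gamma]$.
\item\label{it:fin} The properties PMF and PFF pass to subgroups and to overgroups of finite index.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:crit}
Let $\sigma_i$ be finite-dimensional unitary representations of $F$ such that $\limsup_i\|\sigma_i(a)\|\leq\|\lambda(|a|)\|$ for all self-adjoint $a\in\C[F]$. Then $\sigma_i$ converge strongly.
\end{lemma}
\begin{proof}
Haagerup's inequality \cite{Haa} gives $\|\lambda(f)\|\leq(L+1)^{3/2}\|f\|_2$ for $f$ supported in $B_L$. Let $a$ be supported in $B_\ell$, and apply the assumption to $(a^*a)^m$. We get
$$\limsup_i\|\sigma_i(a)\|^{2m}\leq(2m\ell+1)^{3/2}\|(a^*a)^m\|_2\leq(2m\ell+1)^{3/2}\|\lambda(a)\|^{2m}.$$
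Letting $m\to\infty$ gives $\limsup_i\|\sigma_i(a)\|\leq\|\lambda(a)\|$. So along any free ultrafilter the $\sigma_i$ define a unital $*$-homomorphism from $C_r^*(F)$ to an ultraproduct of matrix algebras. It is isometric because $C_r^*(F)$ is simple \cite{Pow}.
\end{proof}

\subsection{Signed Cayley graphs}\label{subsec:lab}
Let $G=F/K$, where $K$ is characteristic of finite index.

\begin{defn}
A \emph{labeling} of $G$ is an $n$-tuple $A=(A_1,\dots,A_n)$ of functions $G\to\FF_2$. We regard $A_l(q)$ as the label of the edge $(q,l)$. For $q\in G$ and $w\in F$, let $A(q,w)$ be the sum of the labels along the path from $q$ spelled by $w$.
\end{defn}

We have
\begin{equation}\label{=coc}
A(q,ww')=A(q,w)+A(qw,w').
\end{equation}
Hence the formula
$$(\sigma_A(w)v)(q):=(-1)^{A(q,w)}v(qw)$$
defines a unitary representation $\sigma_A$ of $F$ on $\ell^2(G)$. It is trivial on $K^2$.

For $\alpha\in\Aut(F)$ put $(\alpha^*A)_l(q):=A(\alpha q,\alpha x_l)$. By \eqref{=coc}, $(\alpha^*A)(q,w)=A(\alpha q,\alpha w)$ for all $w$. Thus $\alpha^*$ is linear and invertible, and $\sigma_{\alpha^*A}\simeq\sigma_A\circ\alpha$. Let $\FF_2[G]$ act on functions by right translations. Expanding the word $\alpha x_l$ by \eqref{=coc} gives
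\begin{equation}\label{=Fox}
(\alpha^*A)_l=\Big(\sum_{l'}\partial_{ll'}(\alpha)A_{l'}\Big)\circ\alpha,
\end{equation}
where the Fox derivatives $\partial_{ll'}(\alpha)\in\FF_2[G]$ do not depend on $A$. In particular, if a space $P$ of functions is stable under right translations and under $\Aut(F)$, then $\alpha^*$ is a bijection of $P^n$.

\subsection{Characteristic quotients}

\begin{lemma}\label{lem:half}
Let $\Phi$ be a family of $\FF_2$-valued functions on a set $X$. Suppose that for every finite $X_0\subset X$ with $|X_0|\geq2$, some member of $\Phi$ is non-zero at one or more, but at most half, of the points of $X_0$. Then on any set of at most $2^D$ points, every function is a linear combination of products of at most $D$ members of $\Phi$.
\end{lemma}
\begin{proof}
Halving at most $D$ times gives a product that is non-zero at exactly one point of the set. Remove this point and repeat. The resulting products form a triangular basis.
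\end{proof}

The first part of the next lemma is the usual argument for quantitative residual finiteness, cf.\ \cite{Bou}.

\begin{lemma}\label{lem:N}
There are an integer $c=c(n)\geq1$ and characteristic subgroups $N_g\subset F$, decreasing in $g$, such that the following holds for all large integers $g$.
\begin{enumerate}[(i)]
\item The girth of $N_g$ exceeds $g$, and $n|F/N_g|\leq2^{g^c}$.
\item\label{it:W} There are spaces $W_1\subset W_2\subset\cdots$ of functions $F/N_g\to\FF_2$, stable under left and right translations and under $\Aut(F)$, such that $\dim W_D\leq g^{cD}$, and $W_D$ restricts onto all functions on any set of at most $2^D$ points.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $F$ in $\SL_2(\Z)$. If $1\neq w\in B_g$ then $w-1$ has a non-zero entry of size $e^{O(g)}$. By Chebyshev's bound, this entry is non-zero modulo some prime $p\leq Cg$, where $C=C(n)$. Let $N_g$ be the intersection of the kernels of all homomorphisms $\varphi:F\to\SL_2(\FF_p)$ with $p\leq Cg$. There are at most $(Cg)^{3n+1}$ of them, which gives (i).

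Let $\Phi$ consist of the indicators of the fibers of these $\varphi$. It has $g^{O(1)}$ members, which are permuted by translations and automorphisms. It satisfies the assumption of Lemma \ref{lem:half}: take a $\varphi$ that is not constant on $X_0$, and its least frequent value there. Let $W_D$ be the span of the products of at most $D$ members of $\Phi$.
\end{proof}

\section{Some counting lemmas}\label{sec:count}

\subsection{Small sets and homology covers}
In this section $\nu\neq0$ is a self-adjoint element of $\C[F]$ with non-negative coefficients, supported in $B_\ell$ with $\ell\geq1$. Put $\rho:=\|\lambda(\nu)\|$, so that $\|\nu^m\|_2\leq\rho^m$.

\begin{lemma}\label{lem:trace}
Let $N$ be normal of finite index, let $f\geq0$ be supported on $X\subset F/N$, and let $m\geq2$ be even. Then
$$\sum_{w}\nu(w)\sum_qf(q)f(qw)\leq\big(|X|\,\nu^m(N)\big)^{1/m}\|f\|_2^2.$$
\end{lemma}
\begin{proof}
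The left-hand side is the quadratic form of a symmetric $X\times X$ matrix with non-negative entries. Each diagonal entry of its $m$-th power is at most $\nu^m(N)$.
\end{proof}

\begin{lemma}\label{lem:cover}
For every $\eps>0$ there is $C$ such that $\nu^m(N^2)\leq(\rho+\eps)^m$ for all $m\geq C$ and all normal subgroups $N$ of finite index and girth at least $C(\log m)^2$.
\end{lemma}
\begin{proof}
Let $g$ be the girth, and put $L:=\ell m$. Implied constants depend only on $n$ and $\ell$. The identity contributes at most $\rho^m$. Let $1\neq w\in N^2\cap B_L$. It spells a closed non-backtracking path from the base point of the Cayley graph of $F/N$. Let $\Sigma$ be the subgraph traced, $V\leq L$ its number of vertices, and $\delta\geq2$ its average degree.

The Moore bound for irregular graphs \cite{AHL} gives $V\geq(\delta-1)^{\lfloor g/2\rfloor-1}$. Hence $\delta-2=O(\log m/g)$, and the first Betti number of $\Sigma$ is
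$$\beta=1+V(\delta-2)/2=O(1+m\log m/g).$$
The base point and the vertices of degree at least $3$ cut $\Sigma$ into at most $3\beta$ arcs. The path runs through whole arcs, and through each of them at least twice.

Call the first and the second passage through an arc pieces of the \emph{first} and \emph{second kind}. The rest of the path consists of at most $6\beta$ stretches. Cut these into pieces of the \emph{third kind}, of length less than $g/2$. This can be done so that $w=u_1\cdots u_s$ is a reduced product of $s=O(1+m\log m/g)$ pieces.

The \emph{pattern} of $w$ records the length and the kind of each piece, together with the following data. For a piece of the second kind, it records the corresponding first passage and the relative direction. For a piece of the third kind, it records a time, before the piece starts, at which the path visited the endpoint of the piece. There are $\exp(O(\log m+m(\log m)^2/g))$ patterns. The pattern and the words of the first kind determine $w$, from left to right, because a reduced path of length less than $g/2$ is determined by its endpoints.

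Now suppose that $w=y_1\cdots y_m$ with $y_h\in B_\ell$. For $1\leq i<s$, the first partial product that has $u_1\cdots u_i$ as a prefix lies in $u_1\cdots u_iB_\ell$. Cutting the product at these times gives
$$\nu^m(w)\leq\sum_{m_1+\dots+m_s=m}\ \prod_{i=1}^sf_{m_i}(u_i),\qquad\text{where }f_h(x):=\sum_{y,y'\in B_\ell}\nu^h(y^{-1}xy').$$
Note that $\|f_h\|_\infty\leq\|f_h\|_2\leq|B_\ell|^2\rho^h$. Fix the pattern and the $m_i$. Bound the factors of the third kind by their supremum. Each word of the first kind occurs in exactly two of the remaining factors, once possibly inverted, so we can sum over it by the Cauchy--Schwarz inequality. The result is at most $|B_\ell|^{2s}\rho^m$. There are at most $(m+1)^s$ choices of the $m_i$. Altogether
$$\nu^m(N^2)\leq\rho^m\exp\big(O(\log m+m(\log m)^2/g)\big),$$
and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

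\subsection{The random labeling}
Let $g$ be a large integer and $u:=\lceil\log g\rceil$. With $c$, $N_g$ and $W_D$ as in Lemma \ref{lem:N}, put
$$N:=N_g,\quad N':=N_{g^{3c}},\quad K:=N^2\cap N',\quad Q:=F/N,\quad Q':=F/N',\quad G:=F/K.$$
Let $Y$ be the Cayley graph of $Q$ and $E$ its set of edges. We write $\bar q$ for the image of $q$ in $Q$. Put $R:=2^{g^c}$. Then
$$|E|\leq R,\qquad|Q'|\leq2^{g^{3c^2}},\qquad|G|\leq2^{2R}.$$

For $q\in F$ and $e\in E$, let $z_e(q)\in\FF_2$ count modulo $2$ the passages through $e$ of the path in $Y$ from $1$ spelled by $q$. The \emph{coordinates} $z_e$ are functions on $G$. A point of $G$ is determined by its coordinates and its image in $Q'$. For a labeling $f$ of $Q$, put
$$z_f(q):=f(1,q)=\sum_{e\in E}f(e)z_e(q).$$

\begin{defn}
Let $\cP(D,k)$ be the span of the functions $\psi\,z_{f_1}\cdots z_{f_m}$ on $G$, where $m\leq k$, $f_1,\dots,f_m\in W_D^n$, and $\psi$ is an $\FF_2$-valued function on $Q'$. Let $\cP_k$ be defined in the same way with arbitrary labelings $f_1,\dots,f_m$ of $Q$. For $X\subset G$, let $\cP_k(X)$ be the space of restrictions of $\cP_k$ to $X$.
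\end{defn}

We fix the degrees
$$\Delta:=2^{u^2},\qquad k_*:=u^5\Delta,\qquad k_i:=k_*+(u^2-i)\Delta\quad(1\leq i\leq u^2),$$
and also $j:=u^3\Delta$ and $b:=g^{2c}$. Note that $\Delta$ exceeds any fixed power of $g$, while $\log\Delta=O(u^2)$.

Let $A^{(i)}\in\cP(2^i,k_i)^n$ be independent and uniformly distributed, and let
$$\mathbf A:=A^{(1)}+\dots+A^{(u^2)}.$$
The law of $\mathbf A$ depends only on $n$ and $g$. Most of this section is devoted to the following statement.

\begin{prop}\label{prop:main}
Let $a\in\C[F]$ be self-adjoint and let $\eps>0$. As $g\to\infty$, the probability that
$$\|\sigma_{\mathbf A}(\alpha(a))\|\leq\|\lambda(|a|)\|+4\eps\quad\text{for all }\alpha\in\Aut(F)$$
tends to $1$.
\end{prop}

\subsection{The action of automorphisms}

\begin{lemma}\label{lem:classes}
$\,$
\begin{enumerate}[(i)]
\item\label{it:inv} Each $\alpha^*$ is a linear bijection of $\cP(D,k)^n$.
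\item\label{it:cl} For each $D\geq1$ there is a partition of $\Aut(F)$ into at most
$$2^{\,2nR+n^2|Q'|g^{2cDj}}$$
classes with the following property. If $\alpha,\beta$ lie in the same class, $D'\leq D$, $k\geq j$ and $A\in\cP(D',k)^n$, then $\alpha^*A-\beta^*A\in\cP(D',k-j)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\in W_D^n$. By \S\ref{subsec:lab} applied to $Q$, we have $z_f\circ\alpha=z_{\alpha^*f}$ and $\alpha^*f\in W_D^n$. By \eqref{=coc},
\begin{equation}\label{=shift}
z_f(qw)=z_f(q)+f(\bar q,w),
\end{equation}
and the last term is a function on $Q'$. So $\cP(D,k)$ is stable under automorphisms and right translations. This gives \eqref{it:inv}.

Let $H:=N'/K$. It embeds in $N/N^2$, so it is an elementary abelian $2$-group, and it is normal in $G$. Right translation by $h\in H$ fixes the functions on $Q'$. Hence, by \eqref{=shift}, $h-1$ maps $\cP(D',k)$ into $\cP(D',k-1)$.

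Let $H_D$ be the group of all $h\in H$ with $f(y,h)=0$ for all $y\in Q$ and $f\in W_D^n$. It is normal in $G$, because $f(y,qhq^{-1})=f(y\bar q,h)$. By \eqref{=shift} it acts trivially on $\cP(D',k)$ for $D'\leq D$. Since $W_D$ is stable under left translations, $H_D$ is the common kernel of the homomorphisms $z_f:H\to\FF_2$ with $f\in W_D^n$. Thus $\dim H/H_D\leq ng^{cD}$.

Let $\fa\subset\FF_2[G/H_D]$ be the ideal generated by the elements $h-1$, $h\in H$. Then $\fa^j$ lowers degrees by $j$, and
$$\dim\FF_2[G/H_D]/\fa^j\leq|Q'|(1+ng^{cD})^j\leq|Q'|g^{2cDj}.$$
Put $\alpha$ and $\beta$ in the same class if they induce the same automorphism of $G$ and their $n^2$ Fox derivatives agree in $\FF_2[G/H_D]/\fa^j$. Since $|\Aut(G)|\leq|G|^n$, the number of classes is as stated. The required property follows from \eqref{=Fox}.
\end{proof}

\subsection{Basic spectral lemmas}
Fix $a$ and $\eps$ as in Proposition \ref{prop:main}. We may assume that $\|a\|_1=1$ and $\eps\leq1$. Put $\nu:=|a|$ and $\rho:=\|\lambda(\nu)\|$, and let $\supp a\subset B_\ell$ with $\ell\geq1$. From now on $g$ is large in terms of $n$, $a$ and $\eps$, and implied constants may depend on these three.

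For a labeling $A$ of $G$ and $X\subset G$, let $\theta_A(X)$ be the largest eigenvalue of the compression of $\sigma_A(a)$ to $\ell^2(X)$. It is monotone in $X$. We put $\theta_A(\emptyset):=-\infty$.

\begin{defn}
A \emph{subcube} is a set
$$\cC=\{q\in G\mid z_e(q)=\zeta_e\text{ for all }e\notin S\},$$
given together with the data $S\subset E$ and $\zeta\in\FF_2^{E\setminus S}$. The edges in $S$ are called \emph{free}, and $\dim\cC:=|S|$. Fixing the value of $z_e$ for one free $e$ splits $\cC$ into two subcubes, its \emph{halves along $e$}.
\end{defn}

\begin{lemma}\label{lem:cube}
Let $\cC$ be a subcube.
\begin{enumerate}[(i)]
\item\label{it:loc} The number $\theta_A(\cC)$ depends only on the restrictions of $A_1,\dots,A_n$ to $\cC$.
\item\label{it:dim} $\dim\cP_k(\cC)\leq|Q'|(1+\dim\cC)^k$.
\item\label{it:onto} If $\dim\cC\leq2^D$ then the restriction map $\cP(D,k)\to\cP_k(\cC)$ is onto.
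\end{enumerate}
\end{lemma}
\begin{proof}
The girth of $N$ exceeds $\ell$, so a reduced word in $B_\ell$ passes through each edge of $Y$ at most once. If it joins two points of $\cC$, it therefore uses only free edges and stays in $\cC$. This gives \eqref{it:loc}. Part \eqref{it:dim} holds because only the free coordinates are non-constant on $\cC$.

For \eqref{it:onto}, let $e$ be free. Lemma \ref{lem:N}\eqref{it:W} gives $f\in W_D^n$ that equals $1$ at $e$ and vanishes on the other free edges. Then $z_f-z_e$ is constant on $\cC$.
\end{proof}

\begin{lemma}\label{lem:three}
Let $A$ be any labeling of $G$.
\begin{enumerate}[(i)]
\item\label{it:smallcube} If $\cC$ is a subcube with $\dim\cC\leq e^{\sqrt g}$ then $\theta_A(\cC)\leq\rho+\eps$.
\item\label{it:smallset} If $X\subset G$ and $\log|X|\leq4^{u^2}$ then $\theta_A(X)\leq\rho+2\eps$.
\item\label{it:rand} If $B$ is uniform in $\cP_b^n$ then $\theta_{A+B}(G)\leq\rho+2\eps$ with probability at least $1-2^{-R^3}$.
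\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{it:smallcube} The boundary of the chain $(z_e(q))_{e\in E}$ is $[1]+[\bar q]$. At a vertex that meets no free edge, this boundary is the same for all $q\in\cC$. So the image of $\cC$ in $Q$ has at most $2\dim\cC+1$ points. For $v\in\ell^2(\cC)$, let $f(y)$ be the norm of $v$ on the fiber over $y\in Q$. Then
$$|\langle\sigma_A(a)v,v\rangle|\leq\sum_w\nu(w)\sum_yf(y)f(yw).$$
Apply Lemma \ref{lem:trace} with $m=2\lfloor g/2\ell\rfloor$. By the girth bound, $\nu^m(N)=\nu^m(1)\leq\rho^m$. Hence $\theta_A(\cC)\leq\rho\exp(O(g^{-1/2}))$.

\eqref{it:smallset} Let $m=2\cdot8^{u^2}$. Since $(\log m)^2=O(u^4)=o(g)$, Lemma \ref{lem:cover} gives $\nu^m(K)\leq\nu^m(N^2)\leq(\rho+\eps)^m$. Now apply Lemma \ref{lem:trace} on $G$, and note that $|X|^{1/m}=1+o(1)$.

\eqref{it:rand} Let $m=2R^4$, so that $\ell m\leq2^b$. Apply Lemma \ref{lem:half} to the functions $z_e$ and $1+z_e$ on each fiber of $G\to Q'$. It shows that $\cP_b$ restricts onto all functions on any $2^b$ points. So the labels that $B$ puts on any $\ell m$ edges are independent and uniform. Consequently, for $w\in B_{\ell m}$ the expectation of $\tr\sigma_{A+B}(w)$ vanishes unless $w\in K^2$.

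The girth of $K$ exceeds $g^{3c}$, while $(\log m)^2=O(g^{2c})$. By Lemma \ref{lem:cover},
$$\mathbb E\,\tr\sigma_{A+B}(a)^m\leq|G|\,\nu^m(K^2)\leq2^{2R}(\rho+\eps)^m.$$
Markov's inequality completes the proof.
\end{proof}

\subsection{Key propositions}
Put $\tau:=u^{-6}$ and $\eta:=\eps u^{-8}$. For $0\leq s\leq u^8$ define the scales and thresholds
$$r_s:=\exp\big(\sqrt g\,(1-\tau)^{-s}\big),\qquad\rho_s:=\rho+3\eps+s\eta.$$
Thus $r_{s-1}=r_s^{1-\tau}$, $r_{u^8}\geq R$ and $\rho_{u^8}=\rho+4\eps$. Moreover $r_s^\tau\geq\exp(\sqrt g\,u^{-6})$, which exceeds $\exp(u^C)$ for any fixed $C$ once $g$ is large.

Call $s$ \emph{admissible} if $1\leq s\leq u^8$ and $r_{s-1}<R$. For such $s$ put $r:=r_s$, and define $i$ by
$$2^{i-1}<\log_2r\leq2^i.$$
Since $r<R^2$, we have $1\leq i\leq u^2$. Finally, put
$$t:=\lfloor r^{1-2\tau}\rfloor,\qquad d:=k_i-b,\qquad\cL:=\binom td.$$

\begin{lemma}\label{lem:num}
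For admissible $s$ we have $d\leq t\leq R$, and
$$n|Q'|(1+r)^{k_i-\Delta}\leq\cL,\qquad2nR+n^2|Q'|g^{2c2^ij}\leq\cL.$$
\end{lemma}
\begin{proof}
We have $t\leq r_{s-1}<R$ and $d\leq2k_*=\exp(O(u^2))$. Hence $t/d\geq r^{1-3\tau}$. Since $3\tau d\leq6\Delta/u$ and $b=o(\Delta)$, we obtain
$$\cL\geq(t/d)^d\geq r^{k_i-\Delta/4}.$$
The numbers $2nR$ and $2n^2|Q'|$ are at most $2^\Delta\leq r^{\Delta/2}$, and $(1+r)^{k_i-\Delta}\leq2r^{k_i-\Delta}$. This gives the first inequality. For the second, $2^i<2\log_2r$ implies
$$g^{2c2^ij}\leq r^{4cj\log_2g}\leq r^{6ck_*/u}\leq r^{k_*/4}.\qedhere$$
\end{proof}

For a labeling $A$, let $\Theta_A(r)$ be the maximum of $\theta_A(\cC)$ over the subcubes of dimension at most $r$. The next lemma is the heart of the proof.

\begin{lemma}\label{lem:split}
Let $s$ be admissible and suppose that $\Theta_A(r_{s-1})<\rho_{s-1}$. Let $\cC$ be a subcube with $\theta_A(\cC)\geq\rho_s-\eta/2$. Then $\cC$ has a free edge whose two halves, suitably ordered, satisfy
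$$\theta_A(\cC_0)\geq\theta_A(\cC)-\frac{\eta}{4t},\qquad\theta_A(\cC_1)\geq\theta_A(\cC)-\frac{\eta}{4d}.$$
\end{lemma}
\begin{proof}
Let $T:=\sigma_A(a)$ and $\theta:=\theta_A(\cC)$. Let $v\in\ell^2(\cC)$ be a unit eigenvector of the compression of $T$ with eigenvalue $\theta$, and regard $|v|^2$ as a probability measure. For $e\in E$, let $\zeta_e$ be a most likely value of $z_e$, and let $p_e\leq1/2$ be the probability of the other value. Put
$$\omega_e:=\sum_w\nu(w)\sum_{q:\,z_e(qw)\neq z_e(q)}|v(q)||v(qw)|.$$
A word in $B_\ell$ changes at most $\ell$ coordinates, so $\sum_e\omega_e\leq\ell$.

Suppose that $p_e>0$. Then $e$ is free. Let $\cC_0$ be the half where $z_e=\zeta_e$, let $\cC_1$ be the other half, and write $v=v_0+v_1$ accordingly. We have $\theta\|v_1\|^2=\langle Tv_1,v_1\rangle+\langle Tv_0,v_1\rangle$ and $|\langle Tv_0,v_1\rangle|\leq\omega_e$, and the same holds with the indices exchanged. Therefore
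$$\theta_A(\cC_0)\geq\theta-2\omega_e,\qquad\theta_A(\cC_1)\geq\theta-\omega_e/p_e.$$
Let $S_1:=\{e\mid\omega_e>\eta/8t\}$, so that $|S_1|\leq8t\ell/\eta$. It suffices to find $e\notin S_1$ with $p_e>4d\omega_e/\eta$. Assume that there is none. Then $\sum_{e\notin S_1}p_e\leq4d\ell/\eta$.

Let $m_0:=\lceil1024d\ell/\eta^3\rceil$. Let $X$ be the set of $q\in\cC$ such that $z_e(q)\neq\zeta_e$ for at most $m_0$ edges $e\notin S_1$, and let $v'$ be the restriction of $v$ to $X$. By Markov's inequality, $\|v-v'\|\leq\eta/16$. Since $\langle Tv,v'\rangle=\theta\|v'\|^2$ and $\|v'\|\geq1/2$, we get
$$\langle Tv',v'\rangle\geq(\theta-\eta/8)\|v'\|^2.$$

We now use the IMS localization formula, cf.\ \cite[\S3.1]{CFKS}. Let $\delta(q)$ be the distance in $Y$ from $\bar q$ to the set of endpoints of $S_1$; it is infinite if $S_1$ is empty. Let $J:=\lceil\pi\ell/\sqrt\eta\,\rceil=O(u^4)$, and put
$$\phi:=\frac\pi2\min\Big(1,\max\Big(0,\frac{\delta-\ell}J\Big)\Big),\qquad f_1:=\cos\phi,\qquad f_2:=\sin\phi.$$
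The operator $T-f_1Tf_1-f_2Tf_2$ is obtained from $T$ by multiplying the entry at $(q,qw)$ by $1-\cos(\phi(q)-\phi(qw))$. For $w\in B_\ell$ this factor lies between $0$ and $\frac12(\pi\ell/2J)^2\leq\eta/8$. So the operator has norm at most $\eta/8$. Since $f_1^2+f_2^2=1$, one of the sets
$$X_1:=\{q\in X\mid\delta(q)<\ell+J\},\qquad X_2:=\{q\in X\mid\delta(q)>\ell\}$$
satisfies $\theta_A(X_h)\geq\theta-\eta/4>\rho_{s-1}$. We show that both cases are impossible.

Let $S_2$ be the set of edges with an endpoint within distance $2\ell+J$ of an endpoint of $S_1$. Then
$$|S_2|\leq t\exp(O(u^4))\leq r_{s-1}.$$
A word in $B_\ell$, read from a point of $X_1$, changes only coordinates in $S_2$. So the compression of $T$ to $X_1$ is block diagonal, and each block lies in a subcube with free set $S_2$. Hence $\theta_A(X_1)\leq\Theta_A(r_{s-1})<\rho_{s-1}$.

A word in $B_\ell$, read from a point of $X_2$, changes no coordinate in $S_1$. So the compression of $T$ to $X_2$ is block diagonal, with these coordinates constant on each block. A block has at most $|Q'|(R+1)^{m_0}$ points, and the logarithm of this number is at most $g^{O(1)}\Delta\leq4^{u^2}$. By Lemma \ref{lem:three}\eqref{it:smallset}, $\theta_A(X_2)\leq\rho+2\eps<\rho_{s-1}$.
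\end{proof}

\begin{defn}
Let $s$ be admissible, and let $\Omega$ be the set of binary strings of length $t$ with exactly $d$ ones. Thus $|\Omega|=\cL$. An \emph{$s$-tree} is a family of subcubes $\cC_\mu$, indexed by the prefixes $\mu$ of the strings in $\Omega$, with two properties.
\begin{enumerate}[(i)]
\item The \emph{root} $\cC_\emptyset$ has dimension at most $r_s$.
\item For each proper prefix $\mu$ there are a free edge $e_\mu$ of $\cC_\mu$ and an ordering of the halves along $e_\mu$ such that $\cC_{\mu0}$ is the first half and $\cC_{\mu1}$ is the second, whenever these are defined.
\end{enumerate}
The tree is \emph{bad} for $A$ if $\theta_A(\cC_\mu)>\rho+2\eps$ for all $\mu\in\Omega$.
\end{defn}

An $s$-tree is determined by its root and by the list, for each $\mu\in\Omega$, of the $t$ coordinates fixed on the way to $\cC_\mu$ together with their values. Hence the number of $s$-trees is at most
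\begin{equation}\label{=trees}
3^R(2R)^{t\cL}\leq3^R\,2^{R^2\cL}.
\end{equation}

\begin{prop}\label{prop:tree}
If $\theta_A(G)\geq\rho+4\eps$ then for some admissible $s$ there is an $s$-tree that is bad for $A$.
\end{prop}
\begin{proof}
Let $s$ be minimal with $\Theta_A(r_s)\geq\rho_s$. It exists because $s=u^8$ satisfies this inequality. By Lemma \ref{lem:three}\eqref{it:smallcube}, $s\geq1$. So $\Theta_A(r_{s-1})<\rho_{s-1}$. In particular $\Theta_A(r_{s-1})\neq\Theta_A(r_s)$, which forces $r_{s-1}<R$. Thus $s$ is admissible.

Choose a root with $\theta_A(\cC_\emptyset)\geq\rho_s$, and apply Lemma \ref{lem:split} repeatedly. A prefix contains at most $t$ zeros and at most $d$ ones, so the total loss along it is at most $\eta/4+\eta/4$. Hence the lemma applies at every step, and $\theta_A(\cC_\mu)\geq\rho_s-\eta/2>\rho+2\eps$ for all $\mu$.
\end{proof}

\begin{prop}\label{prop:indep}
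Fix an $s$-tree with root $\cC$, and an $n$-tuple $A^0$ of functions $\cC\to\FF_2$. Let $A$ be uniform in $\cP_{k_i}(\cC)^n$. Then the tree is bad for $A^0+A$ with probability at most $2^{-R^3\cL}$.
\end{prop}
\begin{proof}
The statement makes sense by Lemma \ref{lem:cube}\eqref{it:loc}. Order $\Omega$ lexicographically. For $\mu\in\Omega$ and each prefix of $\mu$ of the form $\mu'1$, take the one of $z_{e_{\mu'}}$ and $1+z_{e_{\mu'}}$ that equals $1$ on $\cC_{\mu'1}$. Let $\chi_\mu$ be the product of these $d$ functions. Then $\chi_\mu=1$ on $\cC_\mu$. If $\mu''<\mu$ in $\Omega$, then at the first place where they differ $\mu''$ has $0$ and $\mu$ has $1$. So $\chi_\mu=0$ on $\cC_{\mu''}$.

Let $B^\mu\in\cP_b^n$, for $\mu\in\Omega$, be uniform and independent of each other and of $A$. Since $d+b=k_i$, we may replace $A$ by $A+\sum_\mu\chi_\mu B^\mu|_{\cC}$ without changing its law. On $\cC_\mu$ the labeling then equals
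$$A^0+A+\sum_{\mu''<\mu}\chi_{\mu''}B^{\mu''}+B^\mu.$$
So the event that its value of $\theta$ on $\cC_\mu$ exceeds $\rho+2\eps$ depends only on $A$ and the $B^{\mu''}$ with $\mu''\leq\mu$. Condition on $A$ and on the $B^{\mu''}$ with $\mu''<\mu$, and extend the part that they determine arbitrarily to $G$. By Lemma \ref{lem:three}\eqref{it:rand} and the monotonicity of $\theta$, the conditional probability of the event is at most $2^{-R^3}$. Multiplying over $\mu\in\Omega$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Recall that $\sigma_{\mathbf A}\circ\alpha\simeq\sigma_{\alpha^*\mathbf A}$. We may treat $a$ and $-a$ separately. So it suffices to bound the probability that $\theta_{\alpha^*\mathbf A}(G)\geq\rho+4\eps$ for some $\alpha$. By Proposition \ref{prop:tree}, in that case some $s$-tree is bad for $\alpha^*\mathbf A$.

Fix an admissible $s$, and let $i$ be the corresponding index. Take the partition of Lemma \ref{lem:classes}\eqref{it:cl} with $D=2^i$. By Lemma \ref{lem:num} it has at most $2^{\cL}$ classes. Fix a class, an element $\beta$ of it, and an $s$-tree with root $\cC$. For any $\alpha$ in this class,
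$$\alpha^*\mathbf A=\sum_{h\leq i}\beta^*A^{(h)}+\sum_{h\leq i}\big(\alpha^*A^{(h)}-\beta^*A^{(h)}\big)+\sum_{h>i}\alpha^*A^{(h)}.$$
The terms of the second sum have degree at most $k_1-j\leq k_i-\Delta$. Those of the third sum have degree at most $k_i-\Delta$ as well. Hence on $\cC$ we have
$$\alpha^*\mathbf A=\sum_{h\leq i}\beta^*A^{(h)}+A'\qquad\text{for some }A'\in\cP_{k_i-\Delta}(\cC)^n.$$
By Lemmas \ref{lem:cube}\eqref{it:dim} and \ref{lem:num}, this space has at most $2^{\cL}$ elements.

Fix one such $A'$, and condition on the $A^{(h)}$ with $h<i$. By Lemma \ref{lem:classes}\eqref{it:inv}, $\beta^*A^{(i)}$ is uniform in $\cP(2^i,k_i)^n$. Since $\dim\cC\leq r_s\leq2^{2^i}$, Lemma \ref{lem:cube}\eqref{it:onto} shows that its restriction is uniform in $\cP_{k_i}(\cC)^n$. By Proposition \ref{prop:indep}, the tree is bad for $\sum_{h\leq i}\beta^*A^{(h)}+A'$ with probability at most $2^{-R^3\cL}$.

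We now sum over $s$, over the classes, over the trees, using \eqref{=trees}, and over $A'$. The total probability is at most
$$\sum_{s\text{ admissible}}2^{\cL}\cdot3^R\,2^{R^2\cL}\cdot2^{\cL}\cdot2^{-R^3\cL}\leq u^8\,2^{-R},$$
which tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Apply Proposition \ref{prop:main} to the countably many self-adjoint $a$ with coefficients in $\mathbb Q(\sqrt{-1})$, and to $\eps=1,1/2,1/3,\dots$. A diagonal argument gives labelings $A_g$ such that
\begin{equation}\label{=unif}
\limsup_{g\to\infty}\ \sup_{\alpha\in\Aut(F)}\|\sigma_{A_g}(\alpha(a))\|\leq\|\lambda(|a|)\|
\end{equation}
for these $a$. By continuity in the $\ell^1$-norm, \eqref{=unif} holds for all self-adjoint $a$.

The representation $\sigma_{A_g}$ is trivial on the characteristic subgroup $K_0:=K^2$, which has finite index. Let $\Pi$ be the image of $\Aut(F)$ in the finite group $\operatorname{GL}(H_1(K_0;\FF_3))$. We claim that the image of $F$ in $\Pi$ is $F/K_0$.

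Clearly $K_0$ acts trivially. An element of $F\setminus K_0$ acts on the Cayley graph of $F/K_0$ as a deck transformation that fixes no vertex and no edge. So its trace on $H_1(K_0;\Z)$ is $1$. This lattice has rank at least $2$, so the action is non-trivial. It has finite order, and therefore remains non-trivial modulo $3$ by Minkowski's lemma. This proves the claim.

Let $\pi_g$ be the representation of $\Pi$ induced from $\sigma_{A_g}$, viewed as a representation of $\Aut(F)$. Its restriction to $F$ is a direct sum of representations $\sigma_{A_g}\circ\alpha$. By \eqref{=unif} and Lemma \ref{lem:crit}, these restrictions converge strongly. \qed

\section{Proof of Theorem \ref{thm:B} and Corollary \ref{cor:C}}\label{sec:B}

\subsection{Proof of Theorem \ref{thm:B}}\label{subsec:B}
In the next proposition $F$ may be any group.

\begin{prop}\label{prop:ext}
Let $F$ be a normal subgroup of a countable group $\Gamma$, with $\Lambda:=\Gamma/F$ exact. Let $\pi_i$ be finite-dimensional unitary representations of $\Gamma$ whose restrictions to $F$ converge strongly. Let $\tau_m$ be strongly convergent representations of $\Lambda$. Then, for suitable $m(i)$, the representations $\pi_i\otimes\tau_{m(i)}$ of $\Gamma$ converge strongly.
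\end{prop}
\begin{proof}
Let $a\in\C[\Gamma]$ and $T_i:=(\pi_i\otimes\lambda_\Lambda)(a)$. By Lemma \ref{lem:std}\eqref{it:ampl}, $\|(\pi_i\otimes\tau_m)(a)\|\to\|T_i\|$ as $m\to\infty$. By a diagonal argument it is enough to show that $\|T_i\|\to\|\lambda_\Gamma(a)\|$.

Choose a set-theoretic section $s:\Lambda\to\Gamma$, and write $\bar\gamma$ for the image of $\gamma$ in $\Lambda$. For finite $X\subset\Lambda$, the compression $1_XT_i1_X$ is unitarily equivalent to the image under $\pi_i$ of the $X\times X$ matrix over $\C[F]$ with entries
$$a_{x,x'}:=\sum_{\gamma:\,\bar\gamma x'=x}a(\gamma)\,s(x)^{-1}\gamma\,s(x').$$
The image of the same matrix under $\lambda_F$ is the compression of $\lambda_\Gamma(a)$ to the preimage of $X$. By Lemma \ref{lem:std}\eqref{it:ampl}, $\|1_XT_i1_X\|$ tends to the norm of this compression. Letting $X$ grow gives $\liminf_i\|T_i\|\geq\|\lambda_\Gamma(a)\|$.

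For the upper bound, let $\delta>0$. By exactness \cite[Theorem 5.1.6]{BO}, there are a finite $X\subset\Lambda$ and non-negative unit vectors $\xi_y\in\ell^2(\Lambda)$, $y\in\Lambda$, such that
$$\supp\xi_y\subset X^{-1}y,\qquad\langle\xi_y,\xi_{\bar\gamma y}\rangle\geq1-\delta\quad\text{for }\gamma\in\supp a.$$
Put $f_x(y):=\xi_y(x)$. Then $\sum_xf_x^2=1$ and $\supp f_x\subset Xx$. The operator $\sum_xf_xT_if_x$ differs from $T_i$ by at most $\delta\|a\|_1$ in norm. Its own norm is at most $\sup_x\|1_{Xx}T_i1_{Xx}\|$, which equals $\|1_XT_i1_X\|$ because $T_i$ commutes with right translations of $\Lambda$. Thus $\limsup_i\|T_i\|\leq\|\lambda_\Gamma(a)\|+\delta\|a\|_1$.
\end{proof}

To prove Theorem \ref{thm:B}, compose the conjugation map $\Gamma\to\Aut(F)$ with the representations of Theorem \ref{thm:A}, and apply Proposition \ref{prop:ext}. If the $\tau_m$ have finite image then so do the tensor products. \qed

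\subsection{Proof of Corollary \ref{cor:C}}\label{subsec:C}
Finite groups, free groups and surface groups are exact, and extensions of exact groups are exact \cite{KW}. So all the quotients below are exact. We use Lemma \ref{lem:std}\eqref{it:fin} without further mention.

(i) We argue by induction, starting from the trivial group. For a factor of rank at least $2$ we apply Theorem \ref{thm:B}. A group $\Z\rtimes\Lambda$ maps to the dihedral groups $(\Z/i)\rtimes\{\pm1\}$, whose regular representations converge strongly on $\Z$. So in this case Proposition \ref{prop:ext} applies directly.

(ii) Let $\Sigma$ be the surface and $P_m(\Sigma)$ its pure braid group, which has finite index in the braid group. The group $P_1(\Sigma)=\pi_1(\Sigma)$ is free or virtually a closed orientable surface group, so it is PFF by (i) and \cite{LM}. Since $\Sigma$ is aspherical, for $m\geq1$ we have the exact sequence \cite{FN}
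$$1\to\pi_1(\Sigma\setminus\{m\text{ points}\})\to P_{m+1}(\Sigma)\to P_m(\Sigma)\to1.$$
The kernel is free of finite rank at least $2$, except when $\Sigma$ is the disc and $m=1$. In that case $P_2(\Sigma)=\Z$. The claim follows by induction from Theorem \ref{thm:B}.

(iii) The mapping class group of a sphere with at most three punctures is finite. That of a torus with at most one puncture is $\SL_2(\Z)$, which is virtually free. By the Birman exact sequence \cite[\S4.2]{FM}, each further puncture extends the pure mapping class group by a free group of finite rank at least $2$.

(iv) The Artin groups of types $B$ and $D$ are semidirect products of a finitely generated free group by a braid group of the disc \cite{CP}. The group $\Aut(F_2)$ is an extension with kernel $F_2$ of the virtually free group $\operatorname{GL}_2(\Z)$. \qed

\end{document}
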